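\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}
\numberwithin{thm}{section}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{lthm}{Theorem}
\renewcommand{\thelthm}{\Alph{lthm}}

\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Fb}{\bar{\mathbf{F}}_p}
\newcommand{\G}{\mathbf{G}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fo}{\mathfrak{o}}
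\newcommand{\fp}{\mathfrak{p}}
\newcommand{\gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Nm}{\mathbf{N}}
\newcommand{\cyc}{\mathrm{cyc}}
\newcommand{\gen}{\mathrm{gen}}

\title{On the cyclotomic $\mu$-invariants of ring class twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p\ge5$ be split in an imaginary quadratic field $K$, and let $H/K$ be a ring class field of conductor and degree $h$ both prime to $p$. We show that Iwasawa's conjecture $\mu=0$ for the cyclotomic $\Z_p$-extension of $H$ holds in at least $\lfloor 3\sqrt h/p^2\rfloor$ of the $h$ character components. This is deduced from a horizontal non-vanishing theorem modulo $p$, with a polynomial rate, for cyclotomic Katz $p$-adic $L$-functions on any prescribed Teichm\"uller branch. We obtain a similar count for Greenberg's conjecture on CM newforms, and the whole of Iwasawa's conjecture for an explicit class of dihedral fields. The proof identifies the periods of the cyclotomic Eisenstein measure modulo $p$ with weight one Eisenstein series, and counts their zeros on the ordinary locus.
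\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $p\ge5$ be a prime, let $W$ be the ring of Witt vectors of $\Fb$, and let $K$ be an imaginary quadratic field with discriminant $-d$ and maximal order $\fo$. We suppose that $p\fo=\fp\bar\fp$ splits and that $p$ does not divide the class number of $K$. To a character $\chi\colon\gal(\bar K/K)\to W^\times$ of finite order is attached the two-variable $p$-adic $L$-function of Katz \cite{Ka76}. Its restriction to the cyclotomic line through $\chi$ is a power series
\[
L_\chi(T)\in W[[T]],
\]
whose definition is recalled in \S\ref{subsec:katz}. One expects that always
\begin{equation}\label{eq:mu}
\mu(L_\chi)=0,\qquad\text{that is,}\qquad L_\chi\not\equiv0\pmod p.
\end{equation}
Through Rubin's main conjecture \cite{Ru}, statement \eqref{eq:mu} implies the $\chi$-part of Iwasawa's conjecture $\mu=0$ \cite{Iw}. It also implies Greenberg's conjecture $\mu=0$ \cite{Gre,EPW} for the CM newforms whose Hecke character is congruent to $\chi$.

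For characters coming from $\Q$, the problem is governed by the theorem of Ferrero--Washington \cite{FW} and by Gross's factorization \cite{Gro}. Its counterpart on the line ramified only at $\fp$ was solved by Gillard \cite{Gi} and Schneps \cite{Sch}, and the anticyclotomic line was treated by Finis \cite{Fi} and Hida \cite{Hi10}. On the cyclotomic line \eqref{eq:mu} is open. The results of Kim--Sun \cite{KS} on weight two forms give $\mu=0$ on some Teichm\"uller branch, which cannot be prescribed. Those of Geng--Zhai \cite{GZ} and Pa\c{s}ol--\c{T}urca\c{s} \cite{PT} require $p$ to be large in terms of the form. Unit $L$-values have been studied in vertical families, where the conductor is a growing power of one auxiliary prime; see \cite{Hi04,BHTY,Ta}.

This article is about the \emph{horizontal} problem. Here $p$ and the branch are fixed, and $\chi$ is twisted by all characters of a large class group, of whose structure nothing is assumed. In characteristic zero, Michel--Venkatesh \cite{MV} showed that the number of nonzero Rankin--Selberg values in such a family is at least a small power of the discriminant, and Burungale--Hida \cite{BH} obtained qualitative growth over CM fields. A qualitative analogue modulo $p$ is considered in \cite{BHT}. For Dirichlet $L$-values modulo $p$, Burungale--Sun \cite{BS} reached essentially the square root of the size of the family. We know of no earlier polynomial lower bound for the number of class group twists satisfying \eqref{eq:mu} at a fixed prime.

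\subsection{Main results}

Let $\cO\subseteq\fo$ be the order of conductor $c$, with $p\nmid c$, and put $h=|\Pic(\cO)|$. Let $\fn\subseteq\fo$ be an ideal prime to $cp$ with $\fo/\fn\simeq\Z/N$, and write $I(N)=[\SL_2(\Z):\Gamma_0(N)]$. The basic case is $c=N=1$. Our first result solves the horizontal problem with exponent $1/2$ when $p\nmid h$.

\begin{lthm}[Theorem \ref{thm:span}, Corollary \ref{cor:count}]\label{thm:A}
Assume $p\nmid h$. Let $\chi$ be a $W$-valued character of finite order, the prime-to-$p$ part of whose conductor is $\fn$. If $n\in\Z_{\ge0}$ satisfies
\begin{equation}\label{eq:threshold}
12h>I(N)\,p^{2n+1}(p+1),
\end{equation}
then at least $p^n$ characters $\nu$ of $\Pic(\cO)$ have $\mu(L_{\chi\nu})=0$ and $\lambda(L_{\chi\nu})<p^n$. In particular,
\begin{equation}\label{eq:count}
\#\{\nu:\mu(L_{\chi\nu})=0\}\ \ge\ \left\lfloor\frac{3}{p^2}\sqrt{\frac{h}{I(N)}}\right\rfloor.
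\end{equation}
\end{lthm}

\begin{rem}
The bound is uniform in $K$, in $c$ and in the branch. For $c=1$ and fixed $p,N$, it is $\gg_\epsilon d^{1/4-\epsilon}$ for large $d$, by Siegel's theorem. When $c=1$ we prove more, namely that the series $L_{\chi\nu}$ span $\Fb[T]/(T^{p^n})$. Thus $p^n$ of them are linearly independent modulo $p$; compare \cite{AR} for the Kubota--Leopoldt series.
\end{rem}

Next, let $F/K$ be a finite abelian extension of degree prime to $p$. Denote by $Y(F)$ the Galois group of the maximal unramified abelian pro-$p$ extension of the cyclotomic $\Z_p$-extension $F_\cyc$. For a character $\chi$ of $\gal(F/K)$, we say that \emph{Iwasawa's conjecture holds for $\chi$} if the $\chi$-component of $Y(F)\hat\otimes W$ is finitely generated over $W$. The conjecture $\mu=0$ for $F$ is the conjunction of these statements.

\begin{lthm}[Corollaries \ref{cor:iwasawa}, \ref{cor:greenberg}]\label{thm:B}
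Assume $p\nmid h$, and let $H$ be the ring class field of $\cO$.
\begin{enumerate}
\item[(i)] Iwasawa's conjecture holds for at least $\lfloor3\sqrt h/p^2\rfloor$ characters of $\gal(H/K)$.
\item[(ii)] Let $\psi$ be a Hecke character of $K$ of conductor $\fn$ and infinity type $(k-1,0)$, with $k\ge2$. The number of $\nu$ such that the CM newform of $\psi\nu$ has cotorsion cyclotomic Selmer group with $\mu=0$ is at least the right hand side of \eqref{eq:count}.
\end{enumerate}
\end{lthm}

When the nontrivial characters are all conjugate, every component is accounted for.

\begin{lthm}[Corollary \ref{cor:full}]\label{thm:C}
Suppose $h$ is a prime larger than $p^3(p+1)/12$, and that $p$ and $-1$ generate $(\Z/h)^\times$. Then the cyclotomic $\mu$-invariant at $p$ vanishes for $H$, for $H(\mu_p)$, and for their finite Galois $p$-extensions.
\end{lthm}

\begin{rem}
We do not prove \eqref{eq:mu} in general. Theorem \ref{thm:A} does not give a positive proportion of the twists, and it does not say which twists are the good ones. The method also says nothing when $p\mid h$ or when $p$ is not split.
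\end{rem}

Let us describe the argument. A Katz $L$-value is a Fourier coefficient, on $\Pic(\cO)$, of an Eisenstein series restricted to CM points. As in \cite{BH}, the task is then to bound the size of a Fourier support from below. Our main observation is that along the cyclotomic line neither the weight of the Eisenstein series nor the character of $\Pic(\cO)$ moves. Consequently, the failure of \eqref{eq:mu} for $\chi\nu$ kills the \emph{same} Fourier coefficient of infinitely many functions, namely of all the periods of a measure on $\Z_p$. Modulo $p$, the $p^n$ periods of depth $n$ are linearly independent Eisenstein series of weight one and level $Np^{2n+2}$. A nonzero combination of them has at most $I(N)p^{2n+1}(p+1)/12$ ordinary zeros, so under \eqref{eq:threshold} they stay independent on the $h$ CM points.

That the periods of the one-variable Eisenstein measure are weight one forms was shown by Zhao \cite{Zh}, who evaluates congruences between them and forms of other weights at ordinary curves by means of weight one Hasse invariants. We use this technique in \S\ref{sec:periods}. A related description of two-variable periods modulo $p$, as functions on a fixed CM curve, is given by Tanaka \cite{Ta}.

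\subsection{Organization}
In \S\ref{sec:measure} we write a multiple of $L_{\chi\nu}$ as a sum over CM points. The periods are studied in \S\ref{sec:periods}, and their zeros are counted in \S\ref{sec:zeros}, where Theorem \ref{thm:A} is proved. Theorems \ref{thm:B} and \ref{thm:C} are deduced in \S\ref{sec:modules}. Appendix \ref{app} checks the formula of \S\ref{sec:measure}, which is standard for $c=1$, for an arbitrary order.

\subsection{Notation}
Fix an isomorphism $\C\simeq\C_p$ and an embedding $K\subset\C$, inducing the prime $\fp$; thus $\fo\subset\Z_p$. Galois characters are regarded as characters of ideals through the Artin map, which sends primes to arithmetic Frobenius elements. A Hecke character has infinity type $(a,b)$ if it sends $(\alpha)$ to $\alpha^a\bar\alpha^b$ for $\alpha\equiv1$ modulo its conductor. Ideals of $\fo$ prime to $c$ are identified with the corresponding ideals of $\cO$, and $\Nm$ is the ideal norm. For $x\in\Z_p^\times$ write $x=\omega(x)\langle x\rangle$, with $\omega$ the Teichm\"uller character, and put
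\[
s(x)=\log_p\langle x\rangle/\log_p(1+p)\in\Z_p.
\]

From now on $p\nmid h$, and $\cO^\times=\{\pm1\}$; the latter is automatic under \eqref{eq:threshold}, which forces $h\ge3$. Let $\chi$ be as in Theorem \ref{thm:A}. Its order is prime to $p$. So there are $i,j\in\Z/(p-1)$ and a primitive $W$-valued Dirichlet character $\xi$ modulo $N$ such that
\begin{equation}\label{eq:type}
\chi((\alpha))=\xi(\alpha\bmod\fn)\,\omega^i(\alpha)\,\omega^j(\bar\alpha)
\end{equation}
for $\alpha\in\fo$ prime to $p\fn$. Taking $\alpha=-1$ gives
\begin{equation}\label{eq:parity}
\xi(-1)=(-1)^{i+j}.
\end{equation}

\subsection{Conventions of modular forms}\label{subsec:conv}
We follow \cite[Chapters II and V]{Ka76}. A \emph{trivialized triple} $(E,\beta,\varphi)$ over a $p$-adically complete $W$-algebra consists of an elliptic curve, an embedding $\beta\colon\mu_N\hookrightarrow E$ and an isomorphism $\varphi\colon\hat E\simeq\hat\G_m$. Let $\bV$ be the ring of generalized $p$-adic modular functions, i.e., of functions of such triples that commute with base change. We use the following facts.
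\begin{enumerate}
\item[(a)] The $q$-expansion map is injective on $\bV$ and on $\bV/p\bV$.
\item[(b)] A classical form $f$ on $\Gamma_1(Np^m)$ with $q$-expansion in $W[[q]]$ is defined over $W$, as a function of elliptic curves with an embedding of $\mu_{Np^m}$ and a differential. It yields an element $f^\gen\in\bV$ with the same $q$-expansion, by
\[
f^\gen(E,\beta,\varphi)=f\big(E,\ \beta\times\varphi^{-1}|_{\mu_{p^m}},\ \varphi^*(dt/t)\big).
\]
\item[(c)] If $N\ge5$, then $\bV/p\bV$ is the union of the coordinate rings of the Igusa curves. These are smooth, irreducible and \'etale over the ordinary locus of $Y_1(N)_{\Fb}$; see also \cite[Chapter 12]{KM}.
\end{enumerate}

\section{The Eisenstein measure on the cyclotomic line}\label{sec:measure}

\subsection{The Katz $L$-function}\label{subsec:katz}
Choose an elliptic curve with CM by $\fo$, defined over a number field, with a good model over $W$, together with an algebraic differential $\omega_0$ generating the differentials of that model. We arrange that its period lattice is $\Omega\fo$. Choose a trivialization $\varphi_0$ over $W$, and define $\Omega_p\in W^\times$ by $\omega_0=\Omega_p\varphi_0^*(dt/t)$.

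Let $\Gamma$ be the Galois group of the $\Z_p^2$-extension of $K$. As the class number of $K$ is prime to $p$, we may identify $\Gamma$ with $(1+p\Z_p)^2$ so that the Artin symbol of $(\alpha)$ is $(\langle\alpha\rangle,\langle\bar\alpha\rangle)$. A character of $\Gamma$ is then a pair $\kappa=(\kappa_1,\kappa_2)$.

Let $\chi'$ be any $W$-valued character of finite order. Its Katz $L$-function is the element $\cL_{\chi'}\in W[[\Gamma]]$ with the following property (\cite{Ka76}, \cite[II.4.14]{dS}; see also \cite[\S3.1]{BDP12}). Whenever $\eta=\chi'\kappa$ is a Hecke character unramified at $p$, of infinity type $(k+r,-r)$ with $k\ge3$ and $r\ge0$,
\begin{equation}\label{eq:interp}
\frac{\cL_{\chi'}(\kappa)}{\Omega_p^{k+2r}}=(k+r-1)!\Big(\frac{2\pi}{\sqrt d}\Big)^r\Big(1-\frac{\eta(\fp)}{p}\Big)\big(1-\eta(\bar\fp)^{-1}\big)\frac{L(\eta^{-1},0)}{\Omega^{k+2r}}.
\end{equation}
Here the complex $L$-function is primitive. Changing $\varphi_0$ multiplies $\cL_{\chi'}$ by a unit. The series $L_{\chi'}(T)$ is the value of $\cL_{\chi'}$ at the cyclotomic character $\kappa_T$, for which
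\begin{equation}\label{eq:kappaT}
\kappa_1(x)=\kappa_2(x)=(1+T)^{s(x)},\qquad\kappa_T(\fa)=(1+T)^{s(\Nm\fa)}.
\end{equation}

\subsection{CM points}
Let $\fa\subseteq\cO$ be an ideal prime to $cN\fp$, and let $E_\fa$ be the curve $\C/\Omega\fa\fn$. The identity of $\C$ induces an isogeny $E_\fa\to\C/\Omega\fo$, which is \'etale over $W$. Pulling back along it, we equip $E_\fa$ with a differential $\omega_\fa$ and a trivialization $\varphi_\fa$. Let $\beta_\fa$ send $\exp(2\pi\sqrt{-1}/N)$ to the point $\Omega\alpha$, where $\alpha\in\fa$ and $\alpha\equiv1\bmod\fn$. We get a trivialized triple
\[
x_\fa=(E_\fa,\beta_\fa,\varphi_\fa)
\]
over $W$. Fix a set $\cR$ of integral ideals prime to $cNp$ representing $\Pic(\cO)$.

\begin{lem}\label{lem:deuring}
The reductions of the $h$ curves $E_\fa$, $\fa\in\cR$, have pairwise distinct $j$-invariants, none of which is $0$ or $1728$.
\end{lem}
\begin{proof}
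These curves are pairwise non-isomorphic and have endomorphism ring $\cO$. Since $p$ is split and prime to $c$, Deuring's theorems \cite[Chapter 13, \S4]{La} show that their reductions are pairwise non-isomorphic and again have endomorphism ring $\cO$. In particular their automorphism groups are $\{\pm1\}$.
\end{proof}

\subsection{The sum over CM points}
Katz's two-variable Eisenstein measure \cite[Chapter VI]{Ka76} assigns to each continuous function $\phi\colon(\Z_p^\times)^2\to W$ with $\phi(-x,-y)=-\xi(-1)\phi(x,y)$ the element $\cE(\phi)\in\bV$ with $q$-expansion
\begin{equation}\label{eq:eis}
\cE(\phi)=\sum_{\substack{a,b\ge1\\p\nmid ab}}\xi(a)\phi(a,b)q^{ab}.
\end{equation}
For a character $\nu$ of $\Pic(\cO)$ and a character $\kappa$ of $\Gamma$, put
\[
\eta=\chi\nu\kappa,\qquad\eta_1(x)=\omega^i(x)\kappa_1(\langle x\rangle),\qquad\eta_2(y)=\omega^j(y)\kappa_2(\langle y\rangle),
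\]
and
\begin{equation}\label{eq:Z}
\cZ_\nu(\kappa)=\sum_{\fa\in\cR}\eta(\fa)\,\eta_2(\Nm\fa)^{-1}\,\cE\big(x^{-1}\eta_1(x)\eta_2(y)^{-1}\big)(x_\fa).
\end{equation}
The integrand has the required parity by \eqref{eq:parity}. Since $\cE$ is a bounded measure, \eqref{eq:Z} defines an element $\cZ_\nu\in W[[\Gamma]]$.

\begin{prop}\label{prop:cm-sum}
We have $\cZ_\nu=P_\nu\cL_{\chi\nu}$ for some $P_\nu\in W[[\Gamma]]$. If $c=1$, then $P_\nu$ is a unit independent of $\nu$.
\end{prop}

This is in substance Katz's construction of $\cL_{\chi\nu}$, and is verified in Appendix \ref{app}. Now put $Z_\nu(T)=\cZ_\nu(\kappa_T)$. By \eqref{eq:kappaT}, the variable $T$ cancels from $\eta(\fa)\eta_2(\Nm\fa)^{-1}$. Hence
\begin{equation}\label{eq:ZT}
Z_\nu(T)=\sum_{\fa\in\cR}\nu(\fa)\,w_\fa\;\cE\big(x^{-1}\omega^i(x)\omega^{-j}(y)(1+T)^{s(x/y)}\big)(x_\fa),
\end{equation}
where $w_\fa=\chi(\fa)\omega^{-j}(\Nm\fa)\in W^\times$ depends on neither $\nu$ nor $T$.

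\section{Modularity of the cyclotomic periods}\label{sec:periods}

Fix $n\in\Z_{\ge0}$. The periods of the measure on $\Z_p$ appearing in \eqref{eq:ZT} are
\[
\Psi_{t,n}=\cE\big(x^{-1}\omega^i(x)\omega^{-j}(y)\,\mathbf 1_{s(x/y)\equiv t\bmod p^n}\big)\in\bV,\qquad t\in\Z/p^n.
\]
Up to a character of finite order, they have weight zero. We compare them with the series
\begin{equation}\label{eq:Phi}
\Phi_{t,n}=\sum_{\substack{a,b\ge1,\ p\nmid ab\\ s(a/b)\equiv t\bmod p^n}}\xi(a)\,\omega^{i-1}(a)\,\omega^{-j}(b)\,q^{ab}\in W[[q]].
\end{equation}

\begin{prop}\label{prop:periods}
The series $\Phi_{t,n}$, $t\in\Z/p^n$, have the following properties.
\begin{enumerate}
\item[(i)] Each is a classical modular form of weight one on $\Gamma_0(Np^{2n+2})$ with character $\xi\omega^{i-j-1}$.
\item[(ii)] $\Psi_{t,n}\equiv\Phi_{t,n}^\gen\pmod{p\bV}$.
\item[(iii)] Their reductions modulo $p$ are linearly independent over $\Fb$.
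\end{enumerate}
\end{prop}

\begin{proof}
(i) Let $\rho$ be one of the $p^n$ characters of $\Z_p^\times$ factoring through $s\bmod p^n$. Its conductor divides $p^{n+1}$. Let $\epsilon_1,\epsilon_2$ be the primitive Dirichlet characters attached to $\xi\omega^{i-1}\rho$ and $\omega^{-j}\rho^{-1}$. Their conductors are $Np^{e_1}$ and $p^{e_2}$ with $0\le e_1,e_2\le n+1$. Their product is $\xi\omega^{i-j-1}$, which is odd by \eqref{eq:parity}. By \cite[Theorem 4.8.1]{DS}, there is a weight one form
\[
g_\rho=a_0+\sum_{a,b\ge1}\epsilon_1(a)\epsilon_2(b)q^{ab}
\]
of level $Np^{e_1+e_2}$ and character $\epsilon_1\epsilon_2$, where $a_0=0$ unless $\epsilon_1$ or $\epsilon_2$ is trivial.

Let $V$ be the operator $f(q)\mapsto f(q^p)$, and put $g_\rho^\flat=(1-\epsilon_1(p)V)(1-\epsilon_2(p)V)g_\rho$. The factor $1-\epsilon_m(p)V$ is the identity if $e_m>0$, and raises the level by $p$ if $e_m=0$. So the level of $g^\flat_\rho$ divides $Np^{2n+2}$. If $a_0\ne0$, one of the two factors is $1-V$, which removes the constant term. Therefore
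\[
g_\rho^\flat=\sum_{p\nmid ab}\xi(a)\omega^{i-1}(a)\omega^{-j}(b)\rho(a/b)q^{ab}.
\]
By orthogonality, $\Phi_{t,n}=p^{-n}\sum_\rho\rho(1+p)^{-t}g^\flat_\rho$. The character of $g^\flat_\rho$ does not depend on $\rho$, and (i) follows.

(ii) As $a^{-1}\equiv\omega^{-1}(a)\bmod p$, the two $q$-expansions are congruent. Apply \S\ref{subsec:conv}(a) and (b).

(iii) Suppose $\sum_t\gamma(t)\Phi_{t,n}=0$ in $\Fb[[q]]$. For a prime $\ell\nmid Np$, the coefficient of $q^\ell$ gives
\begin{equation}\label{eq:coef}
\xi(\ell)\omega^{i-1}(\ell)\,\gamma(s(\ell))+\omega^{-j}(\ell)\,\gamma(-s(\ell))=0.
\end{equation}
Given $t$, choose an integer $u\equiv1\bmod Np$ with $s(u)\equiv t\bmod p^n$. By Dirichlet's theorem there are primes in both classes $\pm u$ modulo $Np^{n+1}$. For $\ell\equiv u$, equation \eqref{eq:coef} reads $\gamma(t)+\gamma(-t)=0$. For $\ell\equiv-u$, it reads $-\gamma(t)+\gamma(-t)=0$, by \eqref{eq:parity}. Since $p$ is odd, $\gamma(t)=0$.
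\end{proof}

\begin{rem}
In the language of \cite[Appendix B]{Zh}, part (ii) says that $A_1\Psi_{t,n}\equiv\Phi_{t,n}$, where $A_1$ is the weight one Hasse invariant modulo $p$. This invariant takes the value $1$ on trivialized triples, which is why it is invisible in our notation.
\end{rem}

\begin{cor}\label{cor:period-formula}
In $W[[T]]/(p,T^{p^n})$ we have
\begin{equation}\label{eq:period-formula}
Z_\nu(T)=\sum_{t\in\Z/p^n}(1+T)^t\sum_{\fa\in\cR}\nu(\fa)\,w_\fa\,\Phi^\gen_{t,n}(x_\fa).
\end{equation}
\end{cor}
\begin{proof}
In this quotient $(1+T)^{p^n}=1$, so $(1+T)^{s(x/y)}$ depends only on $s(x/y)\bmod p^n$. Combine \eqref{eq:ZT} with Proposition \ref{prop:periods}(ii).
\end{proof}

\section{Non-vanishing via zeros on the ordinary locus}\label{sec:zeros}

The goal of this section is the following statement, of which Theorem \ref{thm:A} is a quick consequence.

\begin{thm}\label{thm:span}
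Assume \eqref{eq:threshold}. As $\nu$ runs over the characters of $\Pic(\cO)$, the images of the series $Z_\nu(T)$ span the $\Fb$-vector space $\Fb[T]/(T^{p^n})$. If $c=1$, so do the images of the series $L_{\chi\nu}(T)$.
\end{thm}

We first bound the number of ordinary zeros modulo $p$ of a form whose level is highly divisible by $p$. Lifting the zeros to characteristic zero spares us any study of the bad reduction of the modular curve.

\begin{lem}\label{lem:zeros}
Let $M=Np^m$, and let $\Phi$ be a weight one form with character on $\Gamma_0(M)$ whose $q$-expansion lies in $W[[q]]\setminus pW[[q]]$. Let $y_1,\dots,y_e$ be trivialized triples over $\Fb$ with pairwise distinct $j$-invariants, all different from $0$ and $1728$. If $\Phi^\gen$ vanishes at each of them, then $e\le I(M)/12$.
\end{lem}

\begin{proof}
Let $y$ be one of these triples, and consider the universal deformation of its elliptic curve, over $W[[u]]$. The level structure and the trivialization lift uniquely, because the corresponding moduli problems are \'etale and pro-\'etale. Evaluating $\Phi^\gen$ at the lifted triple gives a series $f_y(u)\in W[[u]]$.

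We claim that $f_y\not\equiv0\bmod p$. To see this we may replace $N$ by a multiple $\ge5$ prime to $p$ and extend the level structure of $y$; this does not change $f_y$. By hypothesis and \S\ref{subsec:conv}(c), the reduction of $\Phi^\gen$ is a nonzero regular function on a smooth irreducible curve. The completed local ring of this curve at $y$ is $\Fb[[u]]$, and the function has image $f_y\bmod p$ there. This image is therefore nonzero.

On the other hand $f_y(0)\equiv0\bmod p$, as $\Phi^\gen(y)=0$. By the Weierstrass preparation theorem, $f_y$ is a unit times a distinguished polynomial of positive degree. So it has a root $u_0$ in the maximal ideal of the ring of integers of a finite extension of $W[1/p]$. Specialize the deformation at $u_0$. By \S\ref{subsec:conv}(b), we obtain an elliptic curve over $\C_p\simeq\C$, with an embedding of $\mu_M$, at which the classical form $\Phi$ vanishes. Its $j$-invariant reduces to that of $y$.

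In this way $y_1,\dots,y_e$ produce $e$ zeros of $\Phi$ in the upper half plane, with distinct $j$-invariants different from $0$ and $1728$. These zeros are non-elliptic and pairwise inequivalent under $\Gamma_0(M)$. The valence formula, applied to a power of $\Phi$ with trivial character, bounds their number by $I(M)/12$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:span}]
Consider the $p^n\times h$ matrix over $\Fb$
\[
B=\big(\Phi^\gen_{t,n}(x_\fa)\bmod p\big)_{t\in\Z/p^n,\ \fa\in\cR}.
\]
We contend that $B$ has rank $p^n$. Otherwise there are $\gamma(t)\in W$, not all divisible by $p$, such that $\Phi=\sum_t\gamma(t)\Phi_{t,n}$ satisfies $\Phi^\gen(x_\fa)\equiv0\bmod p$ for every $\fa\in\cR$. By Proposition \ref{prop:periods}(i) and (iii), $\Phi$ is a weight one form with character on $\Gamma_0(Np^{2n+2})$, and it is nonzero modulo $p$. Lemmas \ref{lem:deuring} and \ref{lem:zeros} then give
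\[
12h\le I(Np^{2n+2})=I(N)\,p^{2n+1}(p+1),
\]
contrary to \eqref{eq:threshold}.

The elements $(1+T)^t$, $t\in\Z/p^n$, form a basis of $\Fb[T]/(T^{p^n})$. By Corollary \ref{cor:period-formula}, the coordinate vector of $Z_\nu$ in this basis is $Bv_\nu$, where $v_\nu=(\nu(\fa)w_\fa)_{\fa\in\cR}$. Since $p\nmid h$ and the $w_\fa$ are units, the $h$ vectors $v_\nu$ form a basis of $\Fb^{\,h}$. Hence the vectors $Bv_\nu$ span the image of $B$, which is the whole space.

If $c=1$, Proposition \ref{prop:cm-sum} shows that the $L_{\chi\nu}$ are obtained from the $Z_\nu$ on multiplying by one and the same unit. The last assertion follows.
\end{proof}

\begin{cor}\label{cor:count}
Theorem \ref{thm:A} holds.
\end{cor}
\begin{proof}
Under \eqref{eq:threshold}, at least $p^n$ of the $Z_\nu$ are nonzero modulo $(p,T^{p^n})$. As $L_{\chi\nu}$ divides $Z_\nu$, the same is true of the corresponding $L_{\chi\nu}$. This means that $\mu(L_{\chi\nu})=0$ and $\lambda(L_{\chi\nu})<p^n$.

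For \eqref{eq:count} we may suppose that its right hand side is at least $1$. Then $h/I(N)\ge p^4/9$, so \eqref{eq:threshold} holds for $n=0$. Take the largest $n$ for which it holds. Since $p\ge5$,
\[
12h/I(N)\le p^{2n+3}(p+1)\le\tfrac65\,p^{2n+4}.
\]
Thus $p^n\ge\sqrt{10}\,p^{-2}\sqrt{h/I(N)}$, which implies \eqref{eq:count}.
\end{proof}

\section{Iwasawa modules and Selmer groups}\label{sec:modules}

\subsection{Descent from the main conjecture}
Let $\chi'$ be a $W$-valued character of finite order, and let $\F$ be a finite field containing the values of its reduction. Put
\[
S(\chi')=\ker\Big(H^1(K_\cyc,\F(\chi'))\longrightarrow\prod_{v\nmid\fp}H^1(I_v,\F(\chi'))\Big),
\]
where $v$ runs over the finite places of $K_\cyc$ not above $\fp$, and $I_v$ is the inertia group.

Choose a finite abelian extension $K_0/K$ of degree prime to $p$ that contains the Hilbert class field and through which $\chi'$ factors. Let $K_\infty$ be its compositum with the $\Z_p^2$-extension of $K$. Let $X$ be the Galois group of the maximal abelian pro-$p$ extension of $K_\infty$ unramified outside $\fp$, and write $X^{\chi'}$ for the $\chi'$-component of $X\hat\otimes W$. We quote two known results.
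\begin{enumerate}
\item[(R1)] $X^{\chi'}$ is a finitely generated torsion $W[[\Gamma]]$-module, and its characteristic ideal is generated by $\cL_{\chi'}$. This is the two-variable main conjecture, \cite[Theorem 4.1(i)]{Ru} combined with \cite[III.1.14]{dS}.
\item[(R2)] $X^{\chi'}$ has no nonzero pseudo-null submodule (\cite{PR}; see \cite[Theorem 5.3]{Ru}).
\end{enumerate}
Rubin assumes that the Hilbert class field does not contain $\mu_p$. This holds here, since $p$ is odd and unramified in that field.

\begin{prop}\label{prop:finite}
If $\mu(L_{\chi'})=0$, then $S(\chi')$ is finite.
\end{prop}
\begin{proof}
By (R2) and the structure theorem, $X^{\chi'}$ embeds in an elementary module with the same characteristic ideal. So by (R1) it is killed by $\cL_{\chi'}$. Let $\sigma$ be a topological generator of the kernel of $\Gamma\to\gal(K_\cyc/K)$. Then $X^{\chi'}/(p,\sigma-1)$ is a finitely generated $\Fb[[T]]$-module killed by the nonzero series $L_{\chi'}\bmod p$. Hence it has finite dimension over $\Fb$.

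Put $D=\gal(K_\infty/K_\cyc)$. Restriction maps $S(\chi')$ to $\Hom_D(X,\F(\chi'))$, with kernel inside the finite group $H^1(D,\F(\chi'))$. After extension of scalars, every such homomorphism factors through $X^{\chi'}/(p,\sigma-1)$. So the target is finite as well.
\end{proof}

\subsection{Class groups}

\begin{cor}\label{cor:iwasawa}
Let $F/K$ be finite abelian of degree prime to $p$, and let $\chi'$ be a character of $\gal(F/K)$ with $\mu(L_{\chi'})=0$. Then Iwasawa's conjecture holds for $\chi'$. In particular, Theorem \ref{thm:B}(i) holds.
\end{cor}
\begin{proof}
As $[F:K]$ is prime to $p$, inflation-restriction identifies $\Hom_{\gal(F/K)}(Y(F),\F(\chi'))$ with a subgroup of $S(\chi')$. It is finite by Proposition \ref{prop:finite}. So the $\chi'$-component of $Y(F)\hat\otimes W$ is finite-dimensional modulo $p$, and it is finitely generated over $W$ by Nakayama's lemma. For the last assertion, apply Theorem \ref{thm:A} with $\chi$ trivial.
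\end{proof}

\begin{cor}\label{cor:full}
Theorem \ref{thm:C} holds.
\end{cor}
\begin{proof}
Put $F=H(\mu_p)$. Since $h$ is a prime larger than $p$, the degree $[F:K]$ is prime to $p$. The characters of $\gal(F/K)$ are the $(\omega^m\circ\Nm)\nu$, with $m\in\Z/(p-1)$ and $\nu$ a character of $\Pic(\cO)$. Fix $m$, and let $\Sigma$ be the set of $\nu$ such that Iwasawa's conjecture holds for $(\omega^m\circ\Nm)\nu$.

Condition \eqref{eq:threshold} holds with $N=1$ and $n=1$. By Theorem \ref{thm:A} and Corollary \ref{cor:iwasawa}, we have $|\Sigma|\ge p$, so $\Sigma$ contains a nontrivial character. The Frobenius automorphism of $W$ acts semilinearly on $Y(F)\hat\otimes W$, which shows that $\Sigma$ is stable under $\nu\mapsto\nu^p$. Complex conjugation acts on $Y(F)$, which shows that $\Sigma$ is stable under $\nu\mapsto\nu^{-1}$. Here we use that both operations fix $\omega\circ\Nm$. By the hypothesis on $(\Z/h)^\times$, the set $\Sigma$ contains every nontrivial character. It contains the trivial one by the Ferrero--Washington theorem \cite{FW} for the abelian field $K(\mu_p)$.

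Thus $\mu=0$ for $F$ and, taking $m=0$, for $H$. For odd $p$, the vanishing of the cyclotomic $\mu$-invariant passes to finite Galois $p$-extensions by Iwasawa's theorem \cite{Iw}.
\end{proof}

\subsection{CM newforms}
Let $\psi$ be as in Theorem \ref{thm:B}(ii). Regard $\psi\nu$ as a $p$-adic Galois character, with values in a finite extension $L/\Q_p$ having ring of integers $\cO_L$ and uniformizer $\varpi$. Put $A_\nu=(L/\cO_L)(\psi\nu)$. The newform of $\psi\nu$ is ordinary at $p$, and its Galois representation is induced from $\psi\nu$. We use the induced lattice, which is the only one up to scaling when the residual representation is irreducible. The character $\psi\nu$ is ramified at $\fp$ and unramified at $\bar\fp$. So Shapiro's lemma identifies Greenberg's Selmer group of the newform over $\Q_\cyc$ with
\[
\Sel(A_\nu)=\ker\Big(H^1(K_\cyc,A_\nu)\longrightarrow\prod_{v\nmid\fp}H^1(I_v,A_\nu)\Big).
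\]

\begin{cor}\label{cor:greenberg}
Theorem \ref{thm:B}(ii) holds.
\end{cor}
\begin{proof}
Let $\chi$ be the Teichm\"uller lift of the reduction of $\psi$. The prime-to-$p$ part of its conductor divides $\fn$, and $I(N')\le I(N)$ when $N'\mid N$. So Theorem \ref{thm:A} provides the required number of $\nu$ with $\mu(L_{\chi\nu})=0$. It suffices to prove that $\Sel(A_\nu)[\varpi]$ is finite for these $\nu$.

The map $H^1(K_\cyc,A_\nu[\varpi])\to H^1(K_\cyc,A_\nu)[\varpi]$ is onto. The preimage of $\Sel(A_\nu)[\varpi]$ maps, with kernel $S(\chi\nu)$, to
\[
\prod_{v\nmid\fp}\ker\big(H^1(I_v,A_\nu[\varpi])\to H^1(I_v,A_\nu)\big)=\prod_{v\nmid\fp}A_\nu^{I_v}/\varpi A_\nu^{I_v}.
\]
Each factor is finite, and it is zero when $A_\nu$ is unramified at $v$. Every prime of $K$ is finitely decomposed in $K_\cyc$, so the product is finite. We conclude by Proposition \ref{prop:finite}.
\end{proof}

\appendix
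\section{Eisenstein series at the CM points of an order}\label{app}

We prove Proposition \ref{prop:cm-sum}. Take integers $k\ge3$ and $r\ge0$ with $k+r\equiv i$ and $-r\equiv j$ modulo $p-1$, and let $\kappa=(x^{k+r},y^{-r})$. An element of $W[[\Gamma]]$ is determined by its values at these characters. By \eqref{eq:type}, $\chi\kappa$ is a Hecke character of conductor $\fn$ and infinity type $(k+r,-r)$. Extend $\eta=\chi\nu\kappa$ to all invertible fractional $\cO$-ideals prime to $\fn$ by $\eta(\fb)=\nu(\fb)\cdot\chi\kappa(\fb\fo)$. Then $\eta(\alpha\cO)=\xi(\alpha)\alpha^{k+r}\bar\alpha^{-r}$.

\subsection{The complex sum}
By \eqref{eq:parity}, $\xi(-1)=(-1)^k$. Let $G$ be the weight $k$ Eisenstein series with nonconstant part $\sum_{a,b\ge1}\xi(a)a^{k-1}q^{ab}$, and let $\delta$ be the Maass--Shimura operator. On a lattice $\Lambda$ with a point $P$ of order $N$, termwise differentiation of the lattice sum for $G$ gives
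\[
\delta^rG(\Lambda,P)=\frac{(-1)^k(k+r-1)!}{2g(\xi^{-1})}\Big(\frac{\pi}{\mathrm{Area}(\C/\Lambda)}\Big)^r\sum_{m\bmod N}\xi^{-1}(m)\sum_{0\ne z\in mP+\Lambda}\frac{\bar z^r}{z^{k+r}}.
\]
Here the Gauss sum $g(\xi^{-1})$ lies in $W^\times$.

Put $\theta=q\frac{d}{dq}$. Katz's comparison of the two differential operators at ordinary CM points (\cite[\S2.6]{Ka78}, \cite[Proposition 1.12]{BDP13}) states that
\[
\theta^rG(x_\fa)=\Omega_p^{k+2r}\,\delta^rG(E_\fa,\beta_\fa,\omega_\fa).
\]
The lattice $\Omega\fa\fn$ has area $|\Omega|^2cN\,\Nm\fa\,\sqrt d/2$. Writing $z=\Omega\alpha$ and $\fb=\alpha\fa^{-1}$, we find
\begin{equation}\label{eq:partial}
\eta(\fa)\Nm\fa^r\,\theta^rG(x_\fa)=\frac{\xi(-1)(k+r-1)!}{g(\xi^{-1})(cN)^r}\Big(\frac{2\pi}{\sqrt d}\Big)^r\Big(\frac{\Omega_p}{\Omega}\Big)^{k+2r}\sum_{\fb}\eta(\fb)^{-1},
\end{equation}
where $\fb$ runs over the invertible integral $\cO$-ideals prime to $\fn$ in the class of $\fa^{-1}$. In particular, the left hand side depends only on the class of $\fa$.

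\subsection{The factors at $p$}
Comparing $q$-expansions, in $\bV[1/p]$ we have
\[
\cE(x^{k+r-1}y^r)=(1-p^rV)(1-\xi(p)p^{k+r-1}V)\,\theta^rG.
\]
The operator $V$ divides a curve by its canonical subgroup and pulls back the extra data along the dual isogeny. For $E_\fa$ that subgroup is $E_\fa[\fp]$, and the dual isogeny is the projection $E_{\bar\fp\fa}\to E_\fa$. Hence $(Vf)(x_\fa)=f(x_{\bar\fp\fa})$.

Since $\eta_2(\Nm\fa)^{-1}=\Nm\fa^r$, each application of $V$ multiplies the sum of \eqref{eq:partial} over the classes by $\eta(\bar\fp)^{-1}p^{-r}$. As $\eta(\fp)\eta(\bar\fp)=\xi(p)p^k$, we get
\begin{equation}\label{eq:euler}
\cZ_\nu(\kappa)=\big(1-\eta(\bar\fp)^{-1}\big)\Big(1-\frac{\eta(\fp)}p\Big)\sum_{\fa\in\cR}\eta(\fa)\Nm\fa^r\,\theta^rG(x_\fa).
\end{equation}

\subsection{The factors at $c$}
Summed over all classes, the series in \eqref{eq:partial} is an absolutely convergent Euler product. At a prime $\ell\nmid c$, its factor is the Euler factor $L_\ell$ of $L(\eta^{-1},0)$. At $\ell\mid c$, its factor is
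\[
\sum_{b\in(\cO_\ell\cap K_\ell^\times)/\cO_\ell^\times}\eta_\ell(b)^{-1},
\]
where $\eta_\ell(b)$ is the value of $\eta$ on the invertible ideal generated by $b$ at $\ell$ and trivial elsewhere. We split this sum in two.

An element of $\cO_\ell\setminus c\fo_\ell$ lies in $\ell^m\fo_\ell^\times$ for some $m<\mathrm{ord}_\ell(c)$. Such elements therefore contribute finitely many terms. The elements of $c\fo_\ell$ contribute $[\fo_\ell^\times:\cO_\ell^\times]\,\eta_\ell(c)^{-1}L_\ell$ if $\nu$ is unramified above $\ell$. Otherwise they contribute $0$; in that case $L_\ell=1$, because the conductor of a ring class character is stable under conjugation.

In either case the factor at $\ell$ equals $L_\ell$ times a finite $\Z$-linear combination of values of $\eta_\ell$, and this combination does not depend on $(k,r)$. Each such value is obtained by evaluating $\kappa$ on a fixed element of $W^\times\cdot\Gamma$. So the factor at $\ell$ is $L_\ell\cdot P_{\nu,\ell}(\kappa)$ for some $P_{\nu,\ell}\in W[\Gamma]$.

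Comparing \eqref{eq:partial} and \eqref{eq:euler} with \eqref{eq:interp}, we arrive at
\[
\cZ_\nu(\kappa)=\xi(-1)\,g(\xi^{-1})^{-1}\,\eta_2(cN)\prod_{\ell\mid c}P_{\nu,\ell}(\kappa)\cdot\cL_{\chi\nu}(\kappa).
\]
The function $\kappa\mapsto\eta_2(cN)$ is given by a unit of $W[[\Gamma]]$ that does not depend on $\nu$. This proves Proposition \ref{prop:cm-sum}.

\end{document}
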